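\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\Ann}{\mathcal{A}}
\newcommand{\sB}{\mathcal{B}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\sH}{\mathcal{H}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\diag}{\mathrm{diag}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title{Irreducible $p$-adic differential modules as limits of split modules, and the local inverse Galois problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
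\maketitle

\begin{abstract}
We construct irreducible $p$-adic differential modules of every rank which satisfy the Robba condition, and we determine exactly which exponents they can have. They are limits of direct sums of modules of rank one, and they stay irreducible on every subannulus and on every finite \'etale cover. So without its non-Liouville hypothesis the $p$-adic Fuchs theorem of Christol and Mebkhout fails even up to semisimplification.

The same construction solves the inverse problem of differential Galois theory for modules satisfying the Robba condition, and for solvable modules over the Robba ring. This is a $p$-adic counterpart of Ramis's theorem on complex local Galois groups. We also show that irreducibility occurs for Gauss's hypergeometric equation, for a dense $G_\delta$ set of values of its third parameter.
\end{abstract}

\tableofcontents

\section{Introduction}

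Fix a prime $p$ and a complete non-archimedean extension $K$ of $\Q_p$. For an open interval $I\subset(0,\infty)$, let $\Ann_I$ be the annulus $|t|\in I$ over $K$, let $R_I$ be its ring of analytic functions, and put $\partial=t\,d/dt$. A differential module on $\Ann_I$ is a vector bundle $M$ with an additive operator $D$ such that $D(fy)=\partial(f)y+fD(y)$. A matrix $N\in M_n(R_I)$ defines the module $M(N)=(R_I^n,\partial+N)$. We shall be concerned with two classes of such modules.

For $a\in\Z_p$, the module $M(a)$ has rank one and should be thought of as generated by $t^a$. We call a module {\it split} if it is isomorphic to
\[
M(a_1)\oplus\cdots\oplus M(a_n),\qquad a_i\in\Z_p .
\]
For arbitrary $M$ and $\rho\in I$, choose a basis on a closed subannulus containing the circle $|t|=\rho$, and let $B_k$ be the matrix of $\binom{D}{k}$ in this basis. The intrinsic generic radius of convergence is
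\[
IR(M,\rho)=\min\Big(1,\ \liminf_{k\to\infty}|B_k|_\rho^{-1/k}\Big).
\]
We call $M$ a {\it Robba module} if it satisfies the Robba condition $IR(M,\rho)=1$ for all $\rho\in I$. This says that the horizontal sections converge on the whole generic disc of radius $\rho$. Split modules are Robba modules.

Robba modules are the $p$-adic analogues of regular singular connections. Christol and Mebkhout \cite{CM97} attached to a Robba module of rank $n$ an exponent $(a_1,\dots,a_n)\in\Z_p^n$. Their $p$-adic Fuchs theorem says that if no difference $a_i-a_j$ is a $p$-adic Liouville number, then $D$ has a constant matrix in some basis. The module is then an iterated extension of modules $M(a)$ and its differential Galois group is commutative. The purpose of this paper is to find out how much of this remains true for arbitrary exponents.

\subsection{Notation}
\begin{itemize}
\item $v_p$ is the valuation with $v_p(p)=1$, and $|x|=p^{-v_p(x)}$; the usual absolute value of an integer $m$ is $|m|_\infty$
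\item $|\sum f_kt^k|_\rho=\sup_k|f_k|\rho^k$; these norms make $R_I$ a Fr\'echet space, and the norm of a vector or matrix is the largest norm of an entry
\item Annuli are open unless we say that they are closed; closed annuli have positive width
\item $\Kb$ is an algebraic closure of $K$
\item $L$ always denotes a complete algebraically closed extension of $\Kb$, and $R_{I,L}$ is the ring of analytic functions on $\Ann_I$ over $L$
\item $a\in\Z_p\setminus\Z$ is {\it Liouville} if, for some $\varepsilon>0$, we have $v_p(a+m)\ge\varepsilon|m|_\infty$ for infinitely many $m\in\Z$
\item $H[N]=HNH^{-1}-\partial(H)H^{-1}$ for $H\in\GL_n(R_I)$; thus $H$ is an isomorphism $M(N)\to M(H[N])$, and $(HH')[N]=H[H'[N]]$
\item Algebraic groups are linear, and $G^\circ$ is the identity component of $G$.
\end{itemize}

\subsection{Limits of split modules}

To $A=(a_1,\dots,a_n)\in\Z_p^n$ we attach its {\it Liouville graph}. Its vertices are $1,\dots,n$, and $i$ is joined to $j$ when $a_i-a_j$ is Liouville. This graph decides whether $A$ can be the exponent of an irreducible module.

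\begin{theorem}\label{thm:exp}
Let $n\ge2$ and $A\in\Z_p^n$. The following are equivalent.
\begin{enumerate}
\item[(i)] The Liouville graph of $A$ is connected.
\item[(ii)] Over some $K$, some annulus carries a Robba module with exponent $A$ which is irreducible on every subannulus.
\item[(iii)] For some open interval $I\ni1$ there is a Robba module on $\Ann_I$, defined over $\Q_p$ and with exponent $A$, whose Galois group contains $\SL_n$ on every subannulus and over every $L$.
\end{enumerate}
\end{theorem}

\noindent{\bf Remarks.}
\begin{enumerate}
\item If $a$ is Liouville then $(0,\dots,0,a)$ satisfies (i). So irreducible Robba modules exist in every rank. We know of no earlier example of rank greater than one. The familiar counterexamples to the Fuchs theorem for Liouville exponents are non-split extensions of $M(0)$ by $M(a)$, which exist because $\partial+a$ need not be surjective.
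\item The implication (ii) $\Rightarrow$ (i) follows from the Fuchs theorem and its refinement by Kedlaya \cite{Ke15} and Kedlaya--Shiho \cite{KS17}. The new part is (i) $\Rightarrow$ (iii). It shows that these two theorems already account for every exponent which forces reducibility on some subannulus.
\item On a connected finite \'etale cover the Galois group is replaced by a subgroup of finite index. The modules in (iii) therefore stay irreducible on all such covers. Since $1\in I$, they also define irreducible modules over the Robba ring.
\end{enumerate}

\subsection{Enlarging the Galois group}

We describe the construction, which occupies Sections~\ref{sec:prelim} to \ref{sec:exp}. Let $N_0$ be a constant matrix and let $X$ be a nilpotent matrix with $[N_0,X]=\alpha X$. For a point $c$ of the annulus and an integer $m$, put $U_m=\exp\big((t/c)^mX\big)$. Since $X$ commutes with $[N_0,X]$, we have
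\begin{equation}\label{eq:basic}
U_m(c)=\exp X,\qquad U_m[N_0]=N_0-(\alpha+m)(t/c)^mX .
\end{equation}
Let $m$ tend to infinity in the usual sense, and to $-\alpha$ in the $p$-adic sense. If the second convergence is fast enough, then $U_m[N_0]$ tends to $N_0$. But at the point $c$, the submodules of $M(U_m[N_0])$ are those of $M(N_0)$ moved by the {\it fixed} matrix $\exp X$.

Suppose that all nearby modules had a submodule of rank one, with a generator satisfying uniform bounds. Passing to the limit would give a line in the fibre at $c$ which is stable under the Galois group $S$ of $M(N_0)$, and also under $\exp(X)S\exp(-X)$. By repeating the step we make it stable under any finite number of conjugates of $S$, which leads to a contradiction. Baire's theorem then removes the uniformity assumption (Proposition~\ref{prop:baire}). The Robba condition passes to the limit by the bounds of Dwork and Robba. The exponent is controlled by a sequence of determinants which our perturbations leave exactly unchanged (Lemma~\ref{lem:det}).

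Taking limits of conjugates of a simple system is the method of Anosov and Katok \cite{AK70} in smooth dynamics. Its combination with Baire's theorem is due to Fathi and Herman \cite{FH77}.

\subsection{The inverse problem}

Suppose now that $K$ is algebraically closed. The Galois groups allowed by the Fuchs theorem are
\begin{equation}\label{eq:ab}
\mu_e\times\Gm^r\times\Ga^s,\qquad p\nmid e,\quad r\ge0,\quad s\in\{0,1\}.
\end{equation}
The next theorem says that in general this restriction applies to one quotient of the Galois group, and that there is no other restriction.

\begin{theorem}\label{thm:inv}
Let $K$ be algebraically closed and let $G$ be an algebraic group over $K$. The following are equivalent.
\begin{enumerate}
\item[(i)] $G$ is the Galois group of a Robba module on some annulus.
\item[(ii)] $G/[G^\circ,G^\circ]$ is isomorphic to one of the groups \eqref{eq:ab}.
\item[(iii)] There is a Robba module on $\Ann_{(0,\infty)}$ whose Galois group on every subannulus is $G$.
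\end{enumerate}
\end{theorem}

In particular, every connected reductive group occurs.

By a differential module over the Robba ring we mean a germ, as $\epsilon\to1$, of differential modules on $\Ann_{(\epsilon,1)}$. Its Galois group is the eventual value of the Galois groups on these annuli. It is {\it solvable} if $IR(M,\rho)\to1$ as $\rho\to1$. This is the condition satisfied by an overconvergent isocrystal on a curve at a boundary point. Combining Theorem~\ref{thm:inv} with a theorem of Kedlaya, we obtain the complete list of groups in this setting as well.

\begin{theorem}\label{thm:solv}
Let $K$ be algebraically closed. An algebraic group $G$ over $K$ is the Galois group of a solvable differential module over the Robba ring if and only if it has a finite normal $p$-subgroup $P$ such that $G/P$ satisfies condition (ii) of Theorem~\ref{thm:inv}.
\end{theorem}

This may be compared with two earlier results.
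\begin{itemize}
\item \underline{Modules with a Frobenius structure}: By the local monodromy theorem of Andr\'e, Kedlaya and Mebkhout \cite{An02,Ke04,Me02}, these are quasi-unipotent, so that $G^\circ$ is trivial or $\Ga$. Theorem~\ref{thm:solv} shows that for a general solvable module $G^\circ$ can be any connected semisimple group.
\item \underline{Complex meromorphic germs}: Ramis proved that $G$ is a Galois group over $\mathbb{C}(\{t\})$ if and only if its quotient by the subgroup generated by all tori has a Zariski dense cyclic subgroup (see \cite[Chapter 11]{PS03}). There the large groups come from irregular singularities, while in Theorem~\ref{thm:inv} there is no irregularity. The two lists differ: $\mathrm{O}_2$ is on Ramis's list but does not satisfy (ii).
\end{itemize}

\subsection{Relation with the hypergeometric equation}

Irreducible Robba modules are also found among the classical equations. Consider
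\begin{equation}\label{eq:gauss}
\partial(\partial+\gamma)y=t(\partial+a)(\partial+b)y,
\end{equation}
the equation of ${}_2F_1(a,b;1+\gamma;t)$.

\begin{theorem}\label{thm:gauss}
Let $a,b\in\Z_{(p)}\setminus\Z$. For every $\gamma\in\Z_p$, equation \eqref{eq:gauss} defines a Robba module on $\Ann_{(0,1)}$. Suppose that for each rational $r>0$ there are infinitely many integers $m>0$ such that
\begin{equation}\label{eq:cond}
v_p(\gamma-m')=\lceil r|m'|_\infty\rceil,\qquad\text{where } m'=m-p^{\lceil rm\rceil}.
\end{equation}
Then the Galois group of this module contains $\SL_2$ on every subannulus and over every $L$. The $\gamma$ with this property form a dense $G_\delta$ subset of $\Z_p$.
\end{theorem}

By contrast, the module is split whenever $\gamma$ is neither an integer nor Liouville, and this holds on a set of full Haar measure. The proof of Theorem~\ref{thm:gauss} is a direct computation and is given in Section~\ref{sec:gauss}.

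\section{Robba modules, exponents and Galois groups}\label{sec:prelim}

This section collects the known results that we use.

\subsection{The Robba condition is closed}

Robba modules are stable under subquotients, extensions, duals, tensor products and extension of $K$ \cite[Chapter 9]{Ke10}. If $p\nmid e$, then $t\mapsto t^e$ maps the generic disc of radius $\rho$ isomorphically onto the generic disc of radius $\rho^e$. So a module is a Robba module if and only if its pullback under this map is.

The effective bounds of Dwork and Robba (\cite{DR80}; see also \cite[Chapter IV, \S3]{DGS}) say that if $M(N)$ is a Robba module of rank $n$, then
\begin{equation}\label{eq:DR}
|B_k|_\rho\le k^{n-1}\max(1,|N|_\rho)^{n-1}\qquad(k\ge1,\ \rho\in I).
\end{equation}

\begin{lemma}\label{lem:closed}
The set of $N\in M_n(R_I)$ for which $M(N)$ is a Robba module is closed.
\end{lemma}
\begin{proof}
The matrix $B_k$ is a polynomial in $N,\partial N,\partial^2N,\dots$, so it depends continuously on $N$. Hence the inequalities \eqref{eq:DR} define a closed set. Conversely, they imply the Robba condition.
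\end{proof}

\subsection{Exponents}

Let $M$ be a Robba module of rank $n$ on $\Ann_I$. After adjoining the roots of unity of $p$-power order to $K$, the Taylor series
\[
\zeta^*=\sum_{k\ge0}(\zeta-1)^k\binom{D}{k}\qquad(\zeta\in\mu_{p^\infty})
\]
define an action of $\mu_{p^\infty}$ on $M$ lying over $f(t)\mapsto f(\zeta t)$. It commutes with morphisms of modules. If $Dy=ay$ with $a\in\Z_p$, then $\zeta^*(t^dy)=\zeta^{d+a}t^dy$.

\begin{definition}
Let $J\subset I$ be a closed interval of positive length, and fix a basis of $M$ over $J$. Then $A\in\Z_p^n$ is an exponent of $M$ over $J$ if there are a constant $C$ and matrices $S_h$ $(h\ge1)$ of functions analytic on $|t|\in J$ such that:
\begin{itemize}
\item $\zeta^*$ multiplies the $j$-th column of $S_h$ by $\zeta^{a_j}$, for all $\zeta\in\mu_{p^h}$;
\item $|S_h|_\rho\le p^{Ch}$ and $|\det S_h|_\rho\ge1$, for all $\rho\in J$.
\end{itemize}
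We say that $M$ has exponent $A$ if this holds for every $J$.
\end{definition}

It is clear from the definition that if $(a_i)$ and $(b_j)$ are exponents of $M$ and $M'$, then their union is an exponent of $M\oplus M'$ and $(a_i+b_j)$ is an exponent of $M\otimes M'$.

Parts (a)--(c) of the next theorem are due to Christol--Mebkhout \cite{CM97} and Dwork \cite{Dw97}; see \cite[\S\S13.5--13.6]{Ke10}. Part (d) is \cite[Theorem 3.4.22]{Ke15}, with the corrected proof of \cite{KS17}.

\begin{theorem}\label{thm:CM}
Let $M$ and $J$ be as above.
\begin{enumerate}
\item[(a)] $M$ has an exponent $A$ over $J$.
\item[(b)] If $A'$ is another one, there are a constant $C$ and permutations $\pi_h$ such that each $a_i-a'_{\pi_h(i)}$ is congruent modulo $p^h$ to an integer $x$ with $|x|_\infty\le Ch$.
\item[(c)] If no $a_i-a_j$ is Liouville, then $M\cong M(N)$ for a constant matrix $N$ with eigenvalues in $\Z_p$. In particular, every Robba module of rank one is some $M(a)$ with $a\in\Z_p$.
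\item[(d)] Suppose that $\{1,\dots,n\}$ is partitioned into two non-empty sets, and that $a_i-a_j$ is neither an integer nor Liouville when $i$ and $j$ lie in different sets. Then $M$ is decomposable on some subannulus.
\end{enumerate}
\end{theorem}

\subsection{Galois groups}\label{sec:galois}

The differential modules on $\Ann_I$ over $L$ form a Tannakian category. Taking the fibre at a point $c\in L$ with $|c|\in I$ is a fibre functor. The Galois group of $M$ is the Tannakian group $\Gal(M)\subset\GL(M_c)$ of the subcategory generated by $M$. Up to isomorphism it is independent of $c$, and it is the Picard--Vessiot group of $M$ over the field of meromorphic functions.

Let $G\subset\GL_n$ be an algebraic group over $K$ with Lie algebra $\g$, and let $N\in\g\otimes R_I$. The tensor functor $V\mapsto(V\otimes R_I,\partial+N)$ on representations of $G$ shows that $\Gal(M(N))\subset G_L$. Taking fibres at $c$ identifies the differential submodules of $V\otimes R_{I,L}$ with the subspaces of $V_L$ stable under $\Gal(M(N))$.

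We use Chevalley's theorem in the following form. Write $K[G]$ as an increasing union of finite-dimensional representations $V_m$, and let $\mathcal V$ be the {\it countable} set of their exterior powers. Then every closed subgroup of $G_L$ is the stabilizer of a line in $V_L$ for some $V\in\mathcal V$. Indeed, if $\mathfrak a$ is its ideal, one takes the top exterior power of $\mathfrak a\cap V_{m,L}$ for large $m$.

\begin{lemma}\label{lem:const}
Let $N_0=\diag(a_1,\dots,a_n)+Z$, where $a_i\in K$ and $Z$ is a constant nilpotent matrix commuting with the first term. On any annulus, over any $L$ and at any point, $\Gal(M(N_0))$ is the product of $\exp(LZ)$ and
\[
\Big\{\diag(s_1,\dots,s_n):\ \prod s_i^{k_i}=1\text{ for all }k\in\Z^n\text{ with }\sum k_ia_i\in\Z\Big\}.
\]
\end{lemma}
\begin{proof}
The fundamental solution $(t/c)^{-N_0}$ shows that the Galois group lies in this product. It surjects onto both factors, because $\partial y=ay$ has a non-zero solution on an annulus only for $a\in\Z$, and $\partial y=1$ has no solution. One factor is unipotent and the other is diagonalizable, so the Galois group is the whole product.
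\end{proof}

\section{The Galois group of a generic limit}\label{sec:baire}

In this section $G\subset\GL_n$ is a connected algebraic group over $K$, and $X_1,\dots,X_d$ is a basis of $\g$. We give a criterion for a generic member of a closed subset of $\g\otimes R_I$ to have Galois group $G$.

\subsection{Bounded submodules}

Fix a representation $V$ of $G$ with a basis, a point $c\in\Kb$, an open interval $J\ni|c|$ with compact closure in $I$, and an integer $C\ge1$.

\begin{definition}\label{def:bad}
For $\Gamma\subset G(\Kb)$, let $\sB(\Gamma)$ be the set of $N\in\g\otimes R_I$ for which there are a field $L$ and a section $y\in V\otimes R_{J,L}$ such that:
\begin{enumerate}
\item[(1)] $|y|_\rho\le1$ for all $\rho\in J$, and $y\wedge(\partial y+Ny)=0$;
\item[(2)] $\max_i|y(c)\wedge X_iy(c)|\ge1/C$;
\item[(3)] $y(c)\wedge gy(c)=0$ for all $g\in\Gamma$.
\end{enumerate}
We call $y$ a witness for $N$.
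\end{definition}

By (1) and (2), the saturation of the subsheaf generated by $y$ is a differential submodule of rank one, with fibre $Ly(c)$ at $c$. This line is stable under $\Gamma$, but not under $G$.

\begin{lemma}\label{lem:ultra}
$\sB(\Gamma)$ is closed in $\g\otimes R_I$.
\end{lemma}
\begin{proof}
Let $N_j\to N$, and let $y_j$ be a witness for $N_j$ over $L_j$. Choose a non-principal ultrafilter $\mathcal U$ on the positive integers. On the ring of bounded sequences $(x_j)\in\prod L_j$, the function $\lim_{\mathcal U}|x_j|$ is a multiplicative seminorm whose kernel is a maximal ideal. The quotient is a valued field containing $\Kb$. Embed it in a field $L$.

Let $f_j=\sum_kf_{j,k}t^k\in R_{J,L_j}$ be a sequence with $|f_j|_\rho$ bounded independently of $j$ and of $\rho\in J$. Let $f_k\in L$ be the class of $(f_{j,k})_j$. As $J$ is open, for each $\rho\in J$ the numbers $|f_{j,k}|\rho^k$ decay geometrically as $k\to\pm\infty$, uniformly in $j$. Hence $f=\sum f_kt^k$ lies in $R_{J,L}$, and $(f_j)\mapsto f$ commutes with sums, products, $\partial$ and evaluation at $c$.

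The sequence $(N_j)$ is bounded on $J$ and is sent to $N$. The image $y$ of $(y_j)$ therefore satisfies (1)--(3) for $N$.
\end{proof}

\subsection{A criterion}

\begin{proposition}\label{prop:baire}
Let $N_0\in\g$ be as in Lemma~\ref{lem:const}, and let $S\subset G$ be its Galois group. Let $\sH$ be a non-empty subset of $G(K[t,t^{-1}])$, and let $\sC$ be the closure of $\{H[N_0]:H\in\sH\}$ in $\g\otimes R_I$. Suppose we are given a countable set of points $c\in\Kb$ whose absolute values form a dense subset of $I$, and for each $c$ a subset $\Sigma_c=\Sigma_c^{-1}$ of $G(\Kb)$, such that:
\begin{enumerate}
\item[(a)] for all $H\in\sH$ and $g\in\Sigma_c$, there is a sequence $H_j\in\sH$ with $H_j(c)=H(c)g$ and $H_j[N_0]\to H[N_0]$;
\item[(b)] the conjugates of $S$ by the elements of the group $\langle\Sigma_c\rangle$ generate a Zariski dense subgroup of $G$.
\end{enumerate}
Then, for $N$ in a dense $G_\delta$ subset of $\sC$, the Galois group of $M(N)$ is $G_L$ on every subannulus and over every $L$.
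\end{proposition}

\begin{proof}
Fix $V,c,J,C$ as above, with $c$ one of the given points. We show that the closed set $\sB(\emptyset)\cap\sC$ has empty interior in $\sC$. Suppose instead that it contains a non-empty open subset $\Omega$ of $\sC$. Write ${}^gS=gS(\Kb)g^{-1}$.

\medskip\noindent{\it Claim.} If $H\in\sH$, $H[N_0]\in\Omega$ and $g_1,\dots,g_k\in\Sigma_c$, then
\[
H[N_0]\in\sB\Big(\bigcup_{i=0}^k{}^{H(c)g_1\cdots g_i}S\Big).
\]

Let $y$ be any witness for $H[N_0]$. Then $H^{-1}y$ generates a line stable under $\partial+N_0$, so the line through $H(c)^{-1}y(c)$ is stable under $S$. The condition with $i=0$ is thus automatic, and this proves the claim for $k=0$.

For $k\ge1$, choose $H_j$ as in (a) for $g=g_1$. For large $j$ we have $H_j[N_0]\in\Omega$. By induction, applied to $H_j$ and $g_2,\dots,g_k$,
\[
H_j[N_0]\in\sB\Big(\bigcup_{i=1}^k{}^{H(c)g_1\cdots g_i}S\Big).
\]
The set on the right does not depend on $j$, and it is closed by Lemma~\ref{lem:ultra}. So it contains $H[N_0]$, and the claim follows.

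\medskip
The lines stable under ${}^gS$ form a Zariski closed subset of $\mathbb P(V)$ defined over $\Kb$. By (b) and the noetherian property, there is a finite subset $F\subset\langle\Sigma_c\rangle$ such that, over any $L$, a line stable under ${}^gS$ for all $g\in F$ is stable under $G$. Since $\Sigma_c=\Sigma_c^{-1}$, we can choose $g_1,\dots,g_k\in\Sigma_c$ so that the products $g_1\cdots g_i$ include all of $F$. By definition of $\sC$, there is an $H\in\sH$ with $H[N_0]\in\Omega$. The claim now gives a witness $y$ such that the line through $H(c)^{-1}y(c)$ is stable under $G$. As $H(c)\in G$, this contradicts condition (2).

Now let $V$ run through $\mathcal V$, let $c$ run through the given points, let $J$ have rational endpoints, and let $C$ be arbitrary. This gives countably many sets $\sB(\emptyset)$. By Baire's theorem, the complement of their union is a dense $G_\delta$ in $\sC$. Let $N$ lie in this complement.

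Suppose that, on some subannulus $\Ann_{I'}$ and over some $L$, the Galois group of $M(N)$ is smaller than $G_L$. Take one of the given points $c$, with $|c|\in I'$, as base point. By Chevalley's theorem, for some $V\in\mathcal V$ there is a differential submodule of rank one of $V\otimes R_{I',L}$ whose fibre at $c$ is not stable under $G$. Since $G$ is connected, this fibre is not stable under $\g$. Choose $J$ with compact closure in $I'$. The submodule is free on the corresponding closed annulus, and a suitable scalar multiple of a generator is a witness for $N$ when $C$ is large. This is a contradiction.
\end{proof}

\section{Proof of Theorem~\ref{thm:exp}}\label{sec:exp}

Clearly (iii) implies (ii).

\subsection{Disconnected graphs}

We show that (ii) implies (i). If all the $a_i-a_j$ are integers, then every Robba module with exponent $A$ is reducible by Theorem~\ref{thm:CM}(c). So under (ii) the $a_i$ fall into at least two classes modulo $\Z$. Join two classes when their difference is Liouville. By Theorem~\ref{thm:CM}(d), the resulting graph is connected. It has at least two vertices, and indices in the same class have the same neighbours in the Liouville graph. Hence the Liouville graph is connected.

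\subsection{Keeping the exponent fixed}

Take $K=\Q_p$ and $N_0=\diag(a_1,\dots,a_n)$, and write $e_1,\dots,e_n$ for the standard basis. When $M(N)$ is a Robba module, we follow Dwork \cite{Dw97} and let $S_h(N)$ be the matrix whose $j$-th column is
\[
p^{-h}\sum_{\zeta\in\mu_{p^h}}\zeta^{-a_j}\zeta^*(e_j).
\]
By Galois invariance it has entries in $R_I$.

\begin{lemma}\label{lem:S}
The matrix $S_h(N)$ depends continuously on $N$, among those $N$ for which $M(N)$ is a Robba module. If $\det S_h(N)=1$ for all $h\ge 1$, then $M(N)$ has exponent $A$.
\end{lemma}
\begin{proof}
By \eqref{eq:DR}, the series $\sum(\zeta-1)^kB_k$ converges uniformly on bounded sets of such $N$. This gives continuity. The $j$-th column of $S_h(N)$ is multiplied by $\zeta^{a_j}$ under $\zeta^*$. Since $v_p(\zeta-1)\ge p^{-h}$ for $\zeta\in\mu_{p^h}$, on a closed subannulus \eqref{eq:DR} gives
\[
|S_h(N)|_\rho\le C_1\,p^h\max\Big(1,\ \sup_{k\ge1}k^{n-1}p^{-k/p^h}\Big)\le C_2\,p^{nh}
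\]
with $C_1,C_2$ independent of $h$. So the $S_h(N)$ satisfy the definition of an exponent.
\end{proof}

For a matrix $Y$ of Laurent polynomials, let $\Pi_h(Y)$ be obtained by keeping in the $(i,j)$ entry only the terms $t^d$ with $d+a_i-a_j\equiv0\pmod{p^h}$. For $H\in\SL_n(\Q_p[t,t^{-1}])$, the action of $\zeta^*$ on $M(H[N_0])$ is the conjugate by $H$ of the action $t^de_i\mapsto\zeta^{d+a_i}t^de_i$. Therefore
\begin{equation}\label{eq:Sh}
S_h(H[N_0])=H\cdot\Pi_h(H^{-1}).
\end{equation}
Put
\[
\sH=\{H\in\SL_n(\Q_p[t,t^{-1}]):\ \det\Pi_h(H^{-1})=1\text{ for all }h\ge1\}.
\]
This set contains the identity. Let $E_{ij}$ denote the matrix units.

\begin{lemma}\label{lem:det}
Let $H\in\sH$ and suppose that $a_i-a_j\notin\Z$. There is a constant $\nu_0$ such that $H(1+xt^mE_{ij})\in\sH$ for all $x\in\Q_p$ and all $m\in\Z$ with $v_p(m+a_i-a_j)>\nu_0$.
\end{lemma}
\begin{proof}
There are finitely many pairs $(d,k)$ such that $t^d$ occurs in the $(j,k)$ entry of $H^{-1}$. Let $\nu_0$ bound the valuations of those numbers $d+a_j-a_k$ which are non-zero. Put $\nu=v_p(m+a_i-a_j)$ and $H'=H(1+xt^mE_{ij})$, so that
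\[
H'^{-1}=H^{-1}-xt^mE_{ij}H^{-1}.
\]
Multiplication by $t^mE_{ij}$ moves a term $t^d$ of the $(j,k)$ entry to a term $t^{d+m}$ of the $(i,k)$ entry. The operator $\Pi_h$ keeps the latter if and only if $p^h$ divides
\[
(d+a_j-a_k)+(m+a_i-a_j).
\]
\begin{itemize}
\item If $h\le\nu$, this holds if and only if $\Pi_h$ keeps the original term. So $\Pi_h(H'^{-1})=(1-xt^mE_{ij})\Pi_h(H^{-1})$.
\item If $h>\nu$, it never holds, because the first summand is zero or has valuation less than $\nu$. So $\Pi_h(H'^{-1})=\Pi_h(H^{-1})$.
\end{itemize}
In both cases the determinant is $1$.
\end{proof}

\subsection{Connected graphs}

We show that (i) implies (iii). Choose $\varepsilon>0$ such that, for each ordered pair $(i,j)$ of adjacent vertices, the inequality
\begin{equation}\label{eq:liou}
v_p(m+a_i-a_j)\ge\varepsilon|m|_\infty
\end{equation}
has infinitely many solutions $m\in\Z$. Put $I=(p^{-\varepsilon/3},p^{\varepsilon/3})$, and let $\sC$ be the closure of $\{H[N_0]:H\in\sH\}$ in $M_n(R_I)$. By Lemma~\ref{lem:closed}, Lemma~\ref{lem:S} and \eqref{eq:Sh}, every $N\in\sC$ defines a Robba module with exponent $A$.

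Let $\tau=(a_1+\dots+a_n)/n$. Since $H[N_0-\tau]=H[N_0]-\tau$, we may study $\sC-\tau$ by applying Proposition~\ref{prop:baire} to $G=\SL_n$ and $N_0-\tau$. For the points $c$ we take those $c\in\overline{\Q}_p$ with $|c|\in I$ such that $c^q\in p^{\Z}$ for some $q\ge1$.

Fix such $c$ and $q$. For each ordered adjacent pair $(i,j)$ choose $l=l(i,j)$ such that \eqref{eq:liou} has infinitely many solutions with $m\equiv l\pmod q$. Let $\Sigma_c$ consist of the matrices $1\pm c^lE_{ij}$. We check the two hypotheses.
\begin{itemize}
\item For these $m$, the matrix $U_m=1\pm c^{l-m}t^mE_{ij}$ has coefficients in $\Q_p$, and $U_m(c)=1\pm c^lE_{ij}$. By \eqref{eq:basic} and \eqref{eq:liou},
\[
|U_m[N_0]-N_0|_\rho\le|c|^l\,p^{-\varepsilon|m|_\infty/3}\qquad(\rho\in I).
\]
So $(HU_m)[N_0]\to H[N_0]$ for each $H\in\sH$. By Lemma~\ref{lem:det}, $HU_m\in\sH$ once $|m|_\infty$ is large. This proves (a).
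\item The Zariski closure of $\langle\Sigma_c\rangle$ contains the root subgroups of $\SL_n$ attached to all ordered adjacent pairs. Since the graph is connected, it is $\SL_n$. The closed subgroup generated by the conjugates of $S$ in (b) is therefore normal. It is not central, by Lemma~\ref{lem:const}, since some $a_i-a_j$ is not an integer. So it is $\SL_n$, which proves (b).
\end{itemize}

We obtain $N\in\sC$ such that $M(N-\tau)$ has Galois group $\SL_n$ on every subannulus and over every $L$. The Galois group of $M(N-\tau)\oplus M(\tau)$ is a subgroup of $\SL_n\times\Gm$ which surjects onto $\SL_n$, so its derived group is $\SL_n\times1$. Hence the Galois group of $M(N)=M(N-\tau)\otimes M(\tau)$ contains $\SL_n$. \qed

\section{Proof of Theorem~\ref{thm:inv} and extension to solvable modules}\label{sec:inv}

Throughout this section $K$ is algebraically closed. In Theorem~\ref{thm:inv} it is clear that (iii) implies (i).

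\subsection{The condition is necessary}

\begin{lemma}\label{lem:finite}
If a Robba module has a finite Galois group, then this group is cyclic of order $e$ prime to $p$, and its characters correspond to the modules $M(i/e)$.
\end{lemma}
\begin{proof}
Let $e$ be the order of the group, let $M$ correspond to its regular representation, and let $(a_1,\dots,a_e)$ be an exponent of $M$ over some $J$. Fix $i$. For $1\le k\le e+1$, the module $M^{\otimes k}$ is a direct sum of copies of $M$, and it has an exponent in which $ka_i$ appears. By Theorem~\ref{thm:CM}(b), for each $h$ the number $ka_i$ is congruent modulo $p^h$ to some $a_j$ plus an integer of size $O(h)$.

Two values of $k$ give the same $j$. So $e!\,a_i$ is congruent modulo $p^h$ to an integer $x_h$ with $|x_h|_\infty=O(h)$. Since $x_{h+1}\equiv x_h\pmod{p^h}$, the sequence $x_h$ is eventually constant. Thus $a_i\in\Q$.

Rational numbers are not Liouville. By Theorem~\ref{thm:CM}(c), the semisimple module $M$ is a direct sum of modules $M(a)$ with $a\in\Z_p$. So the group is commutative, and its character group is a finite subgroup of $\Z_p/\Z$. Such a subgroup is $\frac1e\Z/\Z$ with $p\nmid e$.
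\end{proof}

We show that (i) implies (ii). Let $G$ be the Galois group of a Robba module $M$. All representations of $G$ correspond to Robba modules, so Lemma~\ref{lem:finite} applies to $G/G^\circ$. By the Galois correspondence, the pullback of $M$ to the annulus with coordinate $u=t^{1/e}$ has Galois group $G^\circ$. Conjugation by $G$ on the representations of $G^\circ$ corresponds to pullback by the maps $u\mapsto\zeta u$ for $\zeta\in\mu_e$.
\begin{itemize}
\item A character of $G^\circ$ corresponds to a Robba module of rank one on the cover. By Theorem~\ref{thm:CM}(c) this is some $M(a)$, and so it is invariant under $u\mapsto\zeta u$.
\item The space $\mathrm{Hom}(G^\circ,\Ga)$ embeds in the space of extensions of the trivial module by itself. The latter is the de Rham cohomology group $K\,du/u$ of the cover, on which $\mu_e$ acts trivially.
\end{itemize}
Hence $G^\circ/[G^\circ,G^\circ]\cong\Gm^r\times\Ga^s$ with $s\le1$, and $G$ acts trivially on it. As $G/G^\circ$ is cyclic, $G/[G^\circ,G^\circ]$ is commutative. It is therefore of the form \eqref{eq:ab}.

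\subsection{Generators for $G^\circ$}\label{sec:gen}

Assume that $G$ satisfies (ii). Lift a generator of $G/G^\circ$ to a semisimple element. The closed subgroup it generates is the product of a torus and a finite group, so there is a lift of finite order. Discarding its $p$-part, we get $\sigma\in G$ which generates $G/G^\circ$ and has order prime to $p$. From now on $e$ denotes any positive integer prime to $p$ with $\sigma^e=1$, and $\zeta$ is a primitive $e$-th root of unity.

In this subsection and the next we also assume that the unipotent radical $U$ of $G$ is commutative. By the Levi decomposition, $U$ is a semisimple representation of $G$. The subgroup $U_0$ of its $G^\circ$-invariants maps isomorphically onto the unipotent part of $G^\circ/[G^\circ,G^\circ]$. By (ii), $U_0$ is central in $G$ and has the form $\exp(KZ)$, where $Z$ may be zero.

Let $T$ be a maximal torus of the centralizer $G^\sigma$. Write
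\[
\g=\bigoplus_{\alpha,l}\g_{\alpha,l},
\]
where $T$ acts on $\g_{\alpha,l}$ by the character $\alpha$, and $\sigma$ acts by $\zeta^l$. For $\alpha\ne0$ the elements of $\g_{\alpha,l}$ are nilpotent. Put
\[
\Sigma=\{\exp X:\ X\in\g_{\alpha,l},\ \alpha\ne0,\ l\in\Z/e\}.
\]

\begin{lemma}\label{lem:gen}
$G^\circ$ is generated by $T$, $U_0$ and $\Sigma$.
\end{lemma}
\begin{proof}
The weight spaces with $\alpha\ne0$ generate an ideal of $\g$. So $\Sigma$ generates a closed connected normal subgroup of $G^\circ$, and the image of $T$ in the quotient is central. Hence $T$, $U_0$ and $\Sigma$ generate a closed normal subgroup of $G^\circ$, stable under $\sigma$. Let $Q$ be the quotient by it.

Taking $\sigma$-invariants is exact on Lie algebras. So for any $\sigma$-equivariant quotient $Q'$ of $G^\circ$, the group $(G^\sigma)^\circ$ surjects onto $(Q'^\sigma)^\circ$, and $T$ surjects onto a maximal torus of $Q'^\sigma$.

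Apply this first to $Q'=G^\circ/[G^\circ,G^\circ]$, on which $\sigma$ acts trivially. We see that $TU_0$ surjects onto $Q'$, so $Q$ is perfect. If $Q\ne1$, apply it next to the quotient $Q'$ of $Q$ by its radical, which is a non-trivial semisimple group. An automorphism of finite order of such a group fixes a non-trivial torus pointwise \cite[Lemma 8.1]{Kac}. But $T$ has trivial image in $Q'$. Hence $Q=1$.
\end{proof}

\subsection{An equivariant connection}

Take $I=(0,\infty)$. Call $N\in\g\otimes R_I$ {\it good} if:
\begin{itemize}
\item $N(\zeta t)=\sigma N(t)\sigma^{-1}$;
\item $(V\otimes R_I,\partial+N)$ is a Robba module for every representation $V$ of $G$;
\item the Galois group of $N$, in a faithful representation, is $G^\circ$ on every subannulus.
\end{itemize}

\begin{proposition}\label{prop:good}
If $G$ satisfies (ii) and $U$ is commutative, then a good $N$ exists.
\end{proposition}
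\begin{proof}
Regard $X_*(T)\otimes\Z_p$ as a subset of $\mathrm{Lie}\,T$. We choose $a$ in it such that, for every non-zero character $\alpha$ of $T$:
\begin{itemize}
\item $\alpha(a)\notin\Z$;
\item every class modulo $e$ contains infinitely many $m>0$ with $v_p(\alpha(a)+m)\ge m^2$.
\end{itemize}
Such an $a$ exists by Baire's theorem. Indeed, $\alpha:X_*(T)\otimes\Z_p\to\Z_p$ is continuous and open, and the large integers in any class modulo $e$ are dense in $\Z_p$.

Put $N_0=a+Z$. By Lemma~\ref{lem:const}, its Galois group is $S=TU_0$. In every representation, $N_0$ defines an iterated extension of split modules, hence a Robba module. Let
\[
\sH=\{H\in G^\circ(K[t,t^{-1}]):\ H(\zeta t)=\sigma H(t)\sigma^{-1}\}.
\]
Since $\sigma$ commutes with $N_0$, each $H[N_0]$ has the first two properties of a good element. By Lemma~\ref{lem:closed}, so does each element of the closure $\sC$. It remains to check the hypotheses of Proposition~\ref{prop:baire} for $G^\circ$, with $\Sigma_c=\Sigma$ and any $c\in K^\times$.

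Let $X\in\g_{\alpha,l}$ with $\alpha\ne0$. As $Z$ is central, $[N_0,X]=\alpha(a)X$. For $m\equiv l\pmod e$, the matrix $U_m=\exp((t/c)^mX)$ lies in the group $\sH$. Let $m\to\infty$ subject to $v_p(\alpha(a)+m)\ge m^2$. By \eqref{eq:basic}, we have $U_m(c)=\exp X$ and $U_m[N_0]\to N_0$ in $\g\otimes R_I$. So the sequence $HU_m$ proves (a).

The group generated by the conjugates in (b) contains $T$ and $U_0$. For $s\in T$ it also contains
\[
\exp(X)\,s\,\exp(-X)\,s^{-1}=\exp\big((1-\alpha(s))X\big).
\]
So it contains $\Sigma$, and (b) follows from Lemma~\ref{lem:gen}.
\end{proof}

\subsection{The condition is sufficient}

We show that (ii) implies (iii). The two remaining steps are standard in the inverse problem: the passage to a commutative unipotent radical goes back to Kovacic \cite{Ko69}, and the equivariant descent is used by Mitschi and Singer \cite{MS02}.

Let $U$ now be arbitrary. The group $\overline G=G/[U,U]$ satisfies (ii) and has a commutative unipotent radical. Take a good $\overline N$ for $\overline G$ and the image of $\sigma$. Lift it to $N\in\g\otimes R_I$ using a $\sigma$-equivariant linear section of $\g\to\mathrm{Lie}\,\overline G$. Then $N$ is good:
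\begin{itemize}
\item It is equivariant by construction.
\item Every representation of $G$ has a filtration on whose graded pieces $U$ acts trivially. So $N$ defines an iterated extension of Robba modules.
\item On a subannulus, the Galois group $G'\subset G^\circ$ surjects onto $\overline G^\circ$. Hence $(G'\cap U)[U,U]=U$. As $U$ is nilpotent, this gives $U\subset G'$, and so $G'=G^\circ$.
\end{itemize}

For a representation $V$ of $G$, put
\[
M_V=\{y\in V\otimes R_I:\ y(\zeta t)=\sigma y(t)\}.
\]
With the operator $\frac1e(\partial+N)$, this is a differential module on the annulus $\Ann_{(0,\infty)}$ with coordinate $t^e$. Its pullback is $(V\otimes R_I,\partial+N)$, so it is a Robba module. The functor $V\mapsto M_V$ is an exact tensor functor, and $y\mapsto y(c)$ identifies the fibre at $c^e$ with $V$. So for faithful $V$, the Galois group $G'$ of $M_V$ on any subannulus is a closed subgroup of $G$.

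Let $\ell\subset W$ be a line stable under $G'$ in a representation $W$ of $G$. It is the fibre of a submodule of $M_W$ on the subannulus. Pulling back, we get a submodule for $\partial+N$ with fibre $\ell$ at $c$, so $\ell$ is stable under $G^\circ$. The constant subbundle with fibre $\ell$ is then also a submodule, so it equals the pullback. Evaluating $y(\zeta t)=\sigma y(t)$ at $t=c$, for a section $y$ of the original submodule with $y(c)\ne0$, gives $\sigma\ell=\ell$. Thus $\ell$ is stable under $G$. By Chevalley's theorem, $G'=G$. \qed

\subsection{Solvable modules}

We now prove Theorem~\ref{thm:solv}, using the following result of Kedlaya \cite[\S3.8]{Ke15}.

\begin{theorem}\label{thm:Ked}
Let $G$ be the Galois group of a solvable module over the Robba ring. There is a finite normal $p$-subgroup $P\subset G$ such that the representations of $G/P$ correspond to germs of Robba modules.
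\end{theorem}

The group $G/P$ is then the Galois group of a Robba module on some $\Ann_{(\epsilon,1)}$. By Theorem~\ref{thm:inv}, the condition of Theorem~\ref{thm:solv} is necessary.

Conversely, let $P\subset G$ be as in Theorem~\ref{thm:solv}. As in Section~\ref{sec:gen}, choose $\sigma\in G$, of order $e$ prime to $p$, which generates $G/G^\circ P$. The connected group $G^\circ$ centralizes the finite normal subgroup $P$, so $G$ is a quotient of
\[
\widetilde G=(G^\circ\times P)\rtimes\langle\sigma\rangle .
\]
Solvability is preserved by tensor operations and subquotients, so it suffices to realize $\widetilde G$.

The map $G^\circ\to(G/P)^\circ$ is an isogeny. Hence $\sigma$ acts trivially on $G^\circ/[G^\circ,G^\circ]$, and the unipotent part of this group has dimension at most one. By Theorem~\ref{thm:inv}, there is a Robba module $M_1$ with Galois group $G^\circ\rtimes\langle\sigma\rangle$ over the Robba ring. By Lemma~\ref{lem:finite}, this identifies the quotient $\langle\sigma\rangle$ with the group of the cover $t^{1/e}$.

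Put $F=\overline{\mathbb F}_p((t))$. We embed $F(t^{1/e})$, compatibly with this identification, in a Galois extension of $F$ with group $P\rtimes\langle\sigma\rangle$. If $P$ is elementary abelian, this is possible by Artin--Schreier theory, since $H^1(F(t^{1/e}),\mathbb F_p)$ contains every simple $\mathbb F_p[\langle\sigma\rangle]$-module with infinite multiplicity. In general, a solution modulo the Frattini subgroup of $P$ lifts because $F$ has $p$-cohomological dimension at most one, and every lift is surjective.

This extension lifts to a connected finite \'etale Galois cover of $\Ann_{(\epsilon,1)}$ for $\epsilon$ near $1$. Its structure sheaf has a unit-root Frobenius structure, so it gives a solvable module $M_2$ over the Robba ring, with Galois group $P\rtimes\langle\sigma\rangle$ (see \cite{Ts98}).

The Galois group of $M_1\oplus M_2$ lies in the fibre product of the two groups over $\langle\sigma\rangle$, which is $\widetilde G$. Its identity component surjects onto $G^\circ$, and the whole group surjects onto $P\rtimes\langle\sigma\rangle=\widetilde G/G^\circ$. So it equals $\widetilde G$. \qed

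\section{The hypergeometric equation}\label{sec:gauss}

This section contains the proof of Theorem~\ref{thm:gauss}. It does not use Section~\ref{sec:baire}.

\begin{lemma}\label{lem:poch}
Let $x\in\Z_p$, $k\ge1$ and $w=\max_{1\le j\le k}v_p(x+j)\le\infty$. Then
\[
v_p(k!)+\max(0,w-\log_pk)\le\sum_{j=1}^kv_p(x+j)\le v_p(k!)+w .
\]
\end{lemma}
\begin{proof}
For $h\ge1$, the number of $j$ with $p^h\mid x+j$ is $\lfloor k/p^h\rfloor$ or $\lfloor k/p^h\rfloor+1$. It is non-zero exactly when $h\le w$. Now sum over $h$.
\end{proof}

Let $M_\gamma$ be the module on $\Ann_{(0,1)}$ with basis $y,Dy$ and the relation \eqref{eq:gauss}. Since $1-t$ is a unit on this annulus, the matrix of $D$ is defined and depends continuously on $\gamma$.

Suppose that $\gamma$ is neither an integer nor Liouville. By Lemma~\ref{lem:poch}, the power series in the two solutions
\[
{}_2F_1(a,b;1+\gamma;t),\qquad t^{-\gamma}\,{}_2F_1(a-\gamma,b-\gamma;1-\gamma;t)
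\]
converge for $|t|<1$. They give non-zero maps from $M_\gamma$ to the non-isomorphic simple modules $M(0)$ and $M(-\gamma)$, so $M_\gamma$ is split. Such $\gamma$ are dense in $\Z_p$. By Lemma~\ref{lem:closed}, $M_\gamma$ is a Robba module for every $\gamma\in\Z_p$.

For fixed $r$ and $m$, condition \eqref{eq:cond} defines a non-empty open set of $\gamma$. If $m$ is a large integer in a given ball of $\Z_p$, then this set lies in the same ball. So the union of these sets over $m\ge m_0$ is open and dense, for all $r$ and $m_0$. This proves the last assertion of the theorem.

Now let $\gamma$ satisfy the hypothesis of the theorem. Suppose that $M_\gamma$ is reducible on a subannulus $\Ann_{I'}$ over $L$. By Theorem~\ref{thm:CM}(c) it has a quotient $M(\lambda)$ with $\lambda\in\Z_p$. So \eqref{eq:gauss} has a solution $\sum_{k\in\Z}f_kt^{\lambda+k}$ with $0\ne\sum f_kt^k\in R_{I',L}$. After shifting $\lambda$ by an integer and rescaling, we may assume that $f_0=1$. Choose rational numbers $0<r_-<r<r_+$ with $p^{-r_\pm}\in I'$. For large $k$, convergence gives
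\begin{equation}\label{eq:conv}
v_p(f_{-k})\ge r_+k,\qquad v_p(f_k)\ge-r_-k .
\end{equation}

Put $P(x)=x(x+\gamma)$ and $Q(x)=(x+a-1)(x+b-1)$. The differential equation reads $P(\lambda+k)f_k=Q(\lambda+k)f_{k-1}$. Hence for $k\ge1$,
\begin{equation}\label{eq:rec}
\prod_{j=0}^{k-1}P(\lambda-j)=f_{-k}\prod_{j=0}^{k-1}Q(\lambda-j),\qquad
f_k\prod_{j=1}^kP(\lambda+j)=\prod_{j=1}^kQ(\lambda+j).
\end{equation}
Write $\mu(x,k)=\max_{0\le j<k}v_p(x-j)$. The first identity, together with \eqref{eq:conv} and Lemma~\ref{lem:poch}, shows that for all large $k$,
\begin{equation}\label{eq:mu}
\mu(\lambda,k)+\mu(\lambda+\gamma,k)\ge r_+k .
\end{equation}

\begin{lemma}\label{lem:res}
Let $m$ be an integer with $q=|m|_\infty$ sufficiently large, and suppose that $v_p(\gamma-m)=\nu$, where $\nu=\lceil rq\rceil$. Put $x=\lambda$ if $m>0$, and $x=\lambda+\gamma$ if $m<0$. Then $v_p(x-j)>\nu$ for some integer $j$ with $0\le j<q/2$.
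\end{lemma}
\begin{proof}
Let $x'$ be the other one of $\lambda$ and $\lambda+\gamma$, so that $v_p(x'-x-q)=\nu$. Put $\eta=\min(r,r_+/5)$. By \eqref{eq:mu} with $k=\lfloor q/2\rfloor$, there is a $j$ with $0\le j<q/2$ such that $v_p(x-j)$ or $v_p(x'-j)$ is at least $\eta q$. Put $i=j$ in the first case and $i=j-q$ in the second. Then both
\[
w=v_p(x-i)\qquad\text{and}\qquad w'=v_p(x'-i-q)
\]
are at least $\eta q$. For integers $i'$ with $|i'|_\infty\le q^2$, it follows that:
\begin{itemize}
\item $v_p(x-i')=O(\log q)$ if $i'\ne i$, and $v_p(x'-i')=O(\log q)$ if $i'\ne i+q$;
\item $v_p(\lambda+a+i')$ and $v_p(\lambda+b+i')$ are $O(\log q)$, because $a$ and $b$ are rational and not integers.
\end{itemize}

By \eqref{eq:mu} with $k=q^2$, we have $\max(w,w')\ge r_+q^2/2>\nu$. The difference of $x'-i-q$ and $x-i$ has valuation $\nu$, so $\min(w,w')=\nu$.

Suppose that $i=j-q$. Then $1\le-i\le q$, so $x-i$ is one of the linear factors on the left of the second identity in \eqref{eq:rec} for $k=q$. By Lemma~\ref{lem:poch}, the product on the left has valuation at least $2v_p(q!)+\nu-\log_pq$. The product on the right has valuation at most $2v_p(q!)+O(\log q)$. So $v_p(f_q)\le-rq+O(\log q)$, contradicting \eqref{eq:conv}.

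Thus $i=j$. Then $i+q\ge q$, so $\mu(x',q)=O(\log q)$. Now \eqref{eq:mu} with $k=q$ gives $w\ge r_+q-O(\log q)>\nu$.
\end{proof}

Take a large $m>0$ satisfying \eqref{eq:cond} for our $r$. Put $\nu=\lceil rm\rceil$ and $q'=|m'|_\infty=p^\nu-m$. We have $v_p(\gamma-m')=\lceil rq'\rceil>\nu$, and therefore $v_p(\gamma-m)=\nu$. So Lemma~\ref{lem:res} applies both to $m>0$ and to $m'<0$. It gives integers $j$ and $j'$ with $0\le j<m/2$ and $0\le j'<q'/2$ such that, modulo $p^{\nu+1}$,
\[
\lambda\equiv j,\qquad\lambda+\gamma\equiv j',\qquad\gamma\equiv-q' .
\]
Hence $p^{\nu+1}$ divides $q'+j'-j$. This is impossible, since $0<q'+j'-j<\frac32p^\nu$.

So $M_\gamma$ is irreducible on $\Ann_{I'}$, and its Galois group $G\subset\GL_2$ is reductive. The group $[G^\circ,G^\circ]$ is then either trivial or $\SL_2$. If it were trivial, $G$ would be commutative by the implication (i) $\Rightarrow$ (ii) of Theorem~\ref{thm:inv}, contradicting irreducibility. Therefore $G\supset\SL_2$. \qed

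\end{document}
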